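\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\lb}{\mathfrak l}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}

\title{Anosov representations with prescribed cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

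\begin{document}

\begin{abstract}
Consider any linear cocycle over the geodesic flow of a closed hyperbolic surface, with growth rates in an interval of length less than one. We show that, up to a constant exponential factor and an arbitrarily small error, it is a summand of the Anosov splitting of a representation of the surface group into $\SL(d,\R)$, for every large $d$. The constant one is optimal.

In particular, any finite list of line bundles and any finite list of small enough positive length functions are carried, the latter approximately, by consecutive eigenlines and simple roots of a Borel Anosov representation. The main step makes an arbitrary connection flat by coupling it to a large Fuchsian representation, almost without changing its parallel transport along geodesics.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented hyperbolic surface of genus $g$, and let $Y=T^1S$. A representation $\rho:\pi_1S\to\SL(d,\R)$ defines a flat bundle $V_\rho$ over $Y$, on which parallel transport lifts the geodesic flow. The Anosov property of Labourie \cite{Lab,GW12} asks for a dominated splitting of this linear cocycle. The usual invariants of $\rho$ are read on the summands. Their characteristic classes are the topological invariants of Guichard--Wienhard \cite{GW10}, and their periods are the length spectra of $\rho$ \cite{Sam}. We study the corresponding realization problem.

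\begin{que}\label{que}
Which cocycles over the geodesic flow occur, up to a small error, as summands of the splitting of an Anosov representation? In particular, which bundles and which simple root spectra occur for Borel Anosov representations?
\end{que}

The topological part belongs to the problem of describing the components of the space of Anosov representations \cite[Question 22]{Wie}. The spectral part asks how much of the space of reparametrizations of the geodesic flow, studied by Tholozan \cite{Tho}, is reached by representations.

The known Borel Anosov surface groups are quite special. For Hitchin representations all the eigenline bundles are isomorphic, and every simple root has entropy one \cite{PS}. In odd dimension one can also deform sums of two Fuchsian representations, as Barbot did for $d=3$ \cite{Bar}. Cyclic Higgs bundles give large deformations of these \cite{BD,BDL}. The first non-Hitchin examples in even dimension are tensor products found by Yao--Zhang when $6$ divides $d$ \cite{YZ}. Restrictions on characteristic classes are obtained in \cite{Top}.

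We show that when $d$ is large, essentially every cocycle whose rates are not too spread out occurs.

\subsection{Prescribed cocycles}

Let $X$ be the geodesic vector field. A \emph{cocycle} on a Euclidean vector bundle $\E\to Y$ is an operator $\D=\nabla_X-A$, where $\nabla$ is a metric connection and $A$ is a continuous endomorphism. The solutions of $\D x=0$ along orbits define a linear flow on $\E$. We use the following terms.
\begin{itemize}
\item $\D$ has \emph{rates in} $[a,b]$ if $a\leq\frac{d}{dt}\log|x|\leq b$ for all non-zero solutions. Here $a,b$ may be continuous functions on $Y$.
\item An \emph{$\epsilon$-perturbation} of $\D$ is a cocycle $\D-Q$ with $\|Q\|\leq\epsilon$, where $\|\cdot\|$ is the supremum over $Y$ of the operator norm.
\item Two cocycles are \emph{conjugate} if a continuous bundle isomorphism intertwines their flows.
\end{itemize}
The summands of a dominated splitting are listed from the most expanded to the least expanded.

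\begin{mainthm}\label{thm:A}
Let $\D$ be a cocycle on a real vector bundle $\E\to Y$ of rank $r$, with rates in a constant interval of length less than $1$. Let $\epsilon>0$. For every sufficiently large $d$ there are a representation $\rho:\pi_1S\to\SL(d,\R)$, a dominated splitting $V_\rho=V_1\oplus\dots\oplus V_k$ and an index $p$ such that:
\begin{itemize}
\item[(i)] the cocycle on $V_{p+1}$ is conjugate to an $\epsilon$-perturbation of $\D-c$, for a constant $c\in\R$;
\item[(ii)] the summands $V_{p+1}$ and $V_{k-p}$ have rank $r$, and all the others are line bundles.
\end{itemize}
For finitely many cocycles of the same rank, $p$ can be chosen to depend only on $d$.
\end{mainthm}

In particular, every real vector bundle over $Y$ is a summand of an Anosov splitting.

\subsection{Borel Anosov representations}

For an oriented closed geodesic $\gamma$ of length $\ell(\gamma)$, let $\lambda_1(\gamma)\geq\dots\geq\lambda_d(\gamma)$ be the logarithms of the moduli of the eigenvalues of the holonomy along $\gamma$. The simple roots are $\alpha_j=\lambda_j-\lambda_{j+1}$.

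\begin{mainthm}\label{thm:B}
Let $L_0,\dots,L_k$ be real line bundles over $Y$. Let $f_1,\dots,f_k$ be positive continuous functions on $Y$ with $f_1+\dots+f_k<1$, and let $\epsilon>0$. For every sufficiently large $d$ there are a Borel Anosov representation into $\SL(d,\R)$, with line bundles $V_1,\dots,V_d$, and an index $p$ such that $V_{p+1+i}\simeq L_i$ for $0\leq i\leq k$ and
\[
\Big|\alpha_{p+i}(\gamma)-\int_\gamma f_i\Big|\leq\epsilon\,\ell(\gamma)
\]
for $1\leq i\leq k$ and all closed geodesics $\gamma$.
\end{mainthm}

Thus, up to scale, the simple root spectra of Borel Anosov representations are dense among all reparametrizations of the geodesic flow. For instance they approximate the marked length spectrum of every negatively curved metric on $S$. The constant $1$ cannot be increased in either theorem, see Remark \ref{rem:sharp}.

\begin{maincor}\label{cor:C}
\begin{itemize}
\item[(i)] The number of connected components of the space of Borel Anosov representations of $\pi_1S$ into $\SL(d,\R)$ tends to infinity with $d$.
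\item[(ii)] For every large $d$ there is an index $j$ such that the space of representations of $\pi_1S$ into $\SL(d,\R)$ that are Anosov for all simple roots other than $\alpha_j,\alpha_{d-j}$ has infinitely many connected components.
\end{itemize}
\end{maincor}

These results answer Question \ref{que} in the stable range only. The least admissible $d$ depends on the data, and we do not describe what occurs for a fixed $d$.

\subsection{Our techniques}

We first realize $\D$ inside the parallel transport of a connection on a bundle $E$ over $S$ that is not flat. We then add the Fuchsian bundle $\W_N$ of rank $2N+1$, with $N$ large, and cancel the curvature of $E$ by an off-diagonal term. This term is a sum of many almost closed $1$-forms, supported in discs of radius about $N^{-1/2}$.

The coupling is not small. However it is spread over about $\sqrt N$ eigenlines of $\W_N$, so it has almost no effect along geodesics. A maximum principle gives the estimates, uniform in $N$, needed to make the connection exactly flat. Nested cones then give the splitting.

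Several ingredients have well-known models. Absorbing an error by fast oscillations in new directions goes back to Nash \cite{Nash}. Narasimhan--Ramanan \cite{NR} realize any connection as the projection of a flat one, but the subbundle is not invariant. Our $1$-forms are Eichler--Shimura forms, used as peak sections in the manner of Tian and Donaldson \cite{Tian,Don}. The Laplacian that we invert is the one of Matsushima--Murakami \cite{MM}, and the gradient estimate is of Bakry--\'Emery type \cite{BE}. Checking the Anosov property on the connection form, with quadratic cones nested along geodesics, is the method used for cyclic Higgs bundles in \cite{BD,BDL}.

\subsection{Organization of the paper}

Section \ref{sec:cones} contains two perturbation lemmas for cocycles. In Section \ref{sec:conn} we build connections with a prescribed cocycle. In Section \ref{sec:flat} we make them flat. The main theorems are proved in Section \ref{sec:main}.

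\section{Cocycles and nested cones}\label{sec:cones}

A connection on a bundle over $S$ defines a cocycle on its pullback to $Y$, by parallel transport along geodesics. A representation $\rho$ is Anosov for $\alpha_j$ if and only if the cocycle on $V_\rho$ has a dominated splitting of index $j$ \cite{BPS}. The flip $v\mapsto-v$ then gives one of index $d-j$.

We use the cone criterion, see \cite{BG}. If a continuous field of quadratic cones of dimension $j$ is sent into its interior by the time-one map, then there is a dominated splitting of index $j$. The first summand lies inside the cones and the second lies outside. Dominated splittings of a given index are unique, and those of different indices are nested.

A conjugacy $h$ from $\D$ to $\D'$ is also a conjugacy from $\D-Q$ to $\D'-hQh^{-1}$. It is important below that the constants in the next two lemmas do not depend on the rank.

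\begin{lem}\label{lem:cones}
Let $\D=\D_1\oplus\dots\oplus\D_k$ be a cocycle on an orthogonal sum $V_1\oplus\dots\oplus V_k$. Suppose that $\D_i$ has rates in $[a_i,b_i]$ and that $a_i\geq b_{i+1}+\omega$ for a constant $\omega>0$. Let $\kappa\leq\omega/10$. Then every $\kappa$-perturbation of $\D$ has a dominated splitting whose $i$-th summand is conjugate to a $2\kappa$-perturbation of $\D_i$.
\end{lem}

\begin{proof}
Let $\D-Q$ be the perturbation and fix $i<k$. Write a solution as $x=x_++x_-$, with $x_+\in V_1\oplus\dots\oplus V_i$ and $x_-$ in the remaining summands. Put $\varsigma=|x_-|/|x_+|$. When $\frac14\leq\varsigma\leq4$,
\[
\frac{d}{dt}\log\varsigma\leq-\omega+\kappa|x|\Big(\frac1{|x_+|}+\frac1{|x_-|}\Big)\leq-\omega+6\kappa<0 .
\]
So the cones $\{\varsigma\leq\frac14\}$ and $\{\varsigma\leq4\}$ are strictly nested along the flow. We obtain a dominated splitting $U_i^+\oplus U_i^-$ with $U_i^+\subset\{\varsigma\leq\frac14\}$ and $U_i^-\subset\{\varsigma\geq4\}$.

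Let $V_i'=U_i^+\cap U_{i-1}^-$, where $U_k^+$ and $U_0^-$ are the whole bundle. These bundles form a dominated splitting, and $V_i'$ has the rank of $V_i$. For $x\in V_i'$ with component $x_i\in V_i$, adding the two cone inequalities gives
\[
|x|^2-|x_i|^2\leq\tfrac1{16}\big(|x|^2+|x_i|^2\big).
\]
Hence $|x|\leq2|x_i|$, and the projection $V_i'\to V_i$ is an isomorphism. A solution in $V_i'$ satisfies $\D_ix_i=(Qx)_i$. The right-hand side is a linear function of $x_i$ of norm at most $2\kappa$.
\end{proof}

\begin{lem}\label{lem:remove}
\begin{itemize}
\item[(i)] Let $\D,\D'$ be cocycles on $V,V'$ with rates in two constant intervals at distance $\omega>0$. For every continuous section $Q$ of $\Hom(V,V')$ there is a continuous section $Z$, differentiable along orbits, with $\D'Z-Z\D=Q$ and $\|Z\|\leq\|Q\|/\omega$.
\item[(ii)] Suppose that $\D Z-Z\D=Q$ and $\|Z\|\leq\frac12$. Then $\D-Q-Q'$ is conjugate to a perturbation of $\D$ of size $2\|Q\|\|Z\|+3\|Q'\|$.
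\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\Phi^t,\Phi'^t$ be the two flows. If $V$ has the larger rates, take $Z=\int_0^\infty\Phi'^{t}Q\Phi^{-t}dt$. Otherwise take $Z=-\int_{-\infty}^0\Phi'^{t}Q\Phi^{-t}dt$. In both cases the integrand has norm at most $e^{-\omega|t|}\|Q\|$.

(ii) We have $(\D-Q-Q')(\Id+Z)=(\Id+Z)\D-QZ-Q'(\Id+Z)$, and $\|(\Id+Z)^{-1}\|\leq2$.
\end{proof}

\section{Connections with a prescribed cocycle}\label{sec:conn}

\subsection{Fuchsian bundles}

Fix a lift of the holonomy of $S$ to $\SL(2,\R)$. Let $U$ be a finite-dimensional real $\SL(2,\R)$-module. Equip it with an inner product for which skew-symmetric matrices act skew-symmetrically and symmetric matrices act symmetrically. The associated flat bundle $\mathcal U\to S$ is then Euclidean, and its flat connection decomposes as
\[
D=\nabla-\Psi .
\]
Here $\nabla$ is a metric connection and $\Psi$ is a $\nabla$-parallel $1$-form with symmetric values. For a unit vector $v$, the endomorphism $\Psi(v)$ is conjugate to the action of $\mathrm{diag}(\frac12,-\frac12)$. We call $\mathcal U$ a \emph{Fuchsian bundle}. Bundles of homomorphisms between Fuchsian bundles are Fuchsian, for the Hilbert--Schmidt inner product.

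For $J\in\frac12\mathbb N$ let $\W_J$ be the bundle of the irreducible module $\mathrm{Sym}^{2J}\R^2$, which is said to have \emph{spin} $J$. The eigenvalues of $\Psi(v)$ on $\W_J$ are $\mu=-J,-J+1,\dots,J$. The eigenlines form line bundles $\lb_\mu$ over $Y$. They are $\nabla$-parallel along geodesics, and $\lb_\mu(-v)=\lb_{-\mu}(v)$. The cocycle of $D$ is therefore
\[
\bigoplus_{\mu=-J}^J(\lb_\mu,\nabla_X-\mu).
\]
Let $\lb$ be the top eigenline of $\W_{1/2}$. It restricts to a M\"obius band on each fibre of $Y\to S$. When $2J$ is odd, the top eigenline of $\W_J$ is $\lb^{\otimes2J}\simeq\lb$.

\subsection{Prescribing the diagonal}

A smooth function on $Y$ has \emph{degree at most $m$} if it restricts on each fibre to a trigonometric polynomial of degree at most $m$ in the angle $\theta$.

\begin{lem}\label{lem:diag}
Let $g_{-s},\dots,g_s$ be functions on $Y$ of degree at most $m$, with $g_{-\mu}(-v)=-g_\mu(v)$. Suppose that $\sum_\mu\mu^jg_\mu$ is constant on the fibres for every $0\leq j<m$. Then there is $P\in\Omega^1(S,\End\W_s)$ such that, for all $\mu$ and $v$, the diagonal entry of $P(v)$ on $\lb_\mu(v)$ is $g_\mu(v)$.
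\end{lem}

\begin{proof}
Write $\End\W_s=\bigoplus_{J=0}^{2s}\mathcal V_J$, where $\mathcal V_J$ has spin $J$. This sum is orthogonal for the trace form. Let $q_0,\dots,q_{2s}$ be the orthogonal polynomials of the counting measure on $\{-s,\dots,s\}$.

The polynomials of degree at most $J$ in $\Psi(v)$ lie in $\mathcal V_0\oplus\dots\oplus\mathcal V_J$. By dimension, they fill its zero weight space. Hence $q_J(\Psi(v))$ spans the zero weight space of $\mathcal V_J$. It is enough to find $P_J\in\Omega^1(S,\mathcal V_J)$ with
\begin{equation}\label{eq:PJ}
\tr\big(q_J(\Psi(v))P_J(v)\big)=G_J(v):=\sum_\mu q_J(\mu)g_\mu(v),
\end{equation}
and to put $P=\sum_JP_J$.

Since $q_J$ has the parity of $J$, we have $G_J(-v)=(-1)^{J+1}G_J(v)$. Moreover $G_J$ has degree $0$ if $J<m$, and degree at most $m\leq J$ otherwise. So $G_J$ only involves the modes $e^{ik\theta}$ with $|k|\leq J+1$ and $k\equiv J+1\pmod2$.

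The zero weight vector of $\mathrm{Sym}^{2J}\R^2$ is $x^Jy^J$, which is a multiple of $(\zeta^2-\bar\zeta^2)^J$ for $\zeta=x+iy$. It has a non-zero component in each of the $\SO(2)$-weights $-J,-J+2,\dots,J$. Thus, as $T$ ranges over a fibre of $\mathcal V_J$, the function $\theta\mapsto\tr(q_J(\Psi(v_\theta))T)$ ranges over all real trigonometric polynomials with these modes. Multiplying by $\cos\theta$ and $\sin\theta$ gives all the modes of $G_J$. The left-hand side of \eqref{eq:PJ} is therefore given by a surjective bundle map over $S$, and we apply a smooth right inverse.
\end{proof}

\begin{prop}\label{prop:conn}
Let $B:Y\to M_n(\R)$ be continuous, let $\eta\in M_n(\R)$ and let $\delta>0$. For every large $s\in\frac12+\mathbb N$, and then for every large $\Lambda$, there is a connection on $\W_s\otimes\R^n$ whose cocycle is conjugate to a $\delta$-perturbation of
\begin{equation}\label{eq:model}
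\bigoplus_{\mu=-s}^s\big(\lb_\mu\otimes\R^n,\ \nabla_X-\Lambda\mu-B_\mu\big).
\end{equation}
Here $B_s(v)=B(v)$, $B_{-s}(v)=-B(-v)$, and $B_\mu=\sgn(\mu)\eta$ for $|\mu|<s$.
\end{prop}

\begin{proof}
Choose $B'$ of some finite degree $m\geq1$ with $\|B'-B\|\leq\delta/3$. Choose a set $\mathcal P$ of $K$ primes larger than $m$, where $2^m\|B'\|/K\leq\delta/3$. For $s>m\max\mathcal P$ define a function of $\mu$ by
\[
\beta=\frac1K\sum_{q\in\mathcal P}\sum_{j=0}^m(-1)^j\binom mj\mathbf 1_{s-jq}.
\]
It is an average of $m$-th differences, so $\sum_\mu\beta_\mu\mu^j=0$ for $j<m$. It vanishes for $\mu<0$, and $\beta_s=1$. The points $s-jq$ with $j\geq1$ are distinct, so $|\beta_\mu|\leq2^m/K$ for $\mu\neq s$.

Put
\[
g_\mu(v)=\beta_\mu B'(v)-\beta_{-\mu}B'(-v)+\mathbf 1_{|\mu|<s}\sgn(\mu)\eta .
\]
Then $\|g_\mu-B_\mu\|\leq\delta/3$. Lemma \ref{lem:diag}, applied to each matrix entry, gives a $1$-form $P$ with values in $\End(\W_s\otimes\R^n)$ whose diagonal blocks are the $g_\mu$.

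Consider the connection $\nabla-\Lambda\Psi-P$. Its cocycle is $\D_0-Q$, where $\D_0=\bigoplus_\mu(\nabla_X-\Lambda\mu-g_\mu)$ and $Q$ is off-diagonal and independent of $\Lambda$. The rates of two distinct blocks of $\D_0$ are at distance at least $\Lambda-2\|P\|$. Lemma \ref{lem:remove}(i), applied block by block, gives $Z$ with $\D_0Z-Z\D_0=Q$ and $\|Z\|=O(1/\Lambda)$. By Lemma \ref{lem:remove}(ii), the cocycle is conjugate to a $\delta/3$-perturbation of $\D_0$ when $\Lambda$ is large.
\end{proof}

\section{Making a connection flat}\label{sec:flat}

The goal of this section is the following result.

\begin{thm}\label{thm:flat}
Let $\nabla^E$ be any connection on a Fuchsian bundle $E\to S$, and let $\nu\in\{0,\frac12\}$. Suppose that its cocycle is conjugate to a sum $\bigoplus_i\D_i$, where each $\D_i$ has rates in a constant compact interval disjoint from $\nu+\Z$. Then for every large $N\in\nu+\Z$ there is a flat connection on $E\oplus\W_N$, with unimodular holonomy, whose cocycle is conjugate to a perturbation of size $O(N^{-1/8})$ of
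\[
\bigoplus_i\D_i\ \oplus\ \bigoplus_{\mu=-N}^N(\lb_\mu,\nabla_X-\mu).
\]
\end{thm}

In this section, $\|\cdot\|_\infty$ is the supremum over $S$ of the pointwise Euclidean norm. On homomorphisms this is the Hilbert--Schmidt norm, which is submultiplicative and dominates the operator norm. Constants $C$ may depend on $S$ and $(E,\nabla^E)$, but never on $N$. We write $d$ for the exterior derivative of the flat connection $D$ of a Fuchsian bundle. We identify $2$-forms with sections using the area form $\vol$.

\subsection{Maximum principle}

\begin{lem}\label{lem:G}
Let $\mathcal U$ be a Fuchsian bundle whose irreducible summands all have spin at least $J_0\geq\frac12$. There is a pseudodifferential operator $G:\Omega^2(\mathcal U)\to\Omega^1(\mathcal U)$ of order $-1$, preserving these summands, such that $dG=\Id$ and
\[
\|Gh\|_\infty\leq C_0J_0^{-1/2}\|h\|_\infty .
\]
The constant $C_0$ is absolute.
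\end{lem}

\begin{proof}
Use an oriented orthonormal frame of $TS$. Put $T=\Psi_1^2+\Psi_2^2$, and let $R=-[\Psi_1,\Psi_2]$ be the curvature of $\nabla$. Both are parallel. On the $\SO(2)$-weight $k$ of a summand of spin $J$ we have $T=J(J+1)-k^2$ and $R=\pm ik$. Since $|k|\leq J$, this gives
\begin{equation}\label{eq:T}
T\geq J_0,\qquad T\geq|R| .
\end{equation}
Let $u=(\nabla^*\nabla+T)^{-1}h$, and let $Gh$ be the $1$-form with components
\[
\big((\nabla_2+\Psi_2)u,\ -(\nabla_1+\Psi_1)u\big).
\]
Then $dGh=-\sum_i(\nabla_i-\Psi_i)(\nabla_i+\Psi_i)u=h$. Also $|Gh|^2\leq2q(u)$, where $q(u)=|\nabla u|^2+\langle Tu,u\rangle$.

Write $u=\int_0^\infty u_t\,dt$ with $u_t=e^{-t(\nabla^*\nabla+T)}h$, and let $q_t=q(u_t)$. We have
\[
(\partial_t-\Delta)|u_t|^2=-2q_t\leq-2J_0|u_t|^2 ,
\]
so $\|u_t\|_\infty\leq e^{-J_0t}\|h\|_\infty$. Since $S$ has curvature $-1$, the Bochner formula gives
\begin{align*}
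(\partial_t-\Delta)|\nabla u_t|^2&\leq2|\nabla u_t|^2-2\langle T\nabla u_t,\nabla u_t\rangle+8|\langle R\nabla_2u_t,\nabla_1u_t\rangle|,\\
(\partial_t-\Delta)\langle Tu_t,u_t\rangle&\leq-2\langle T\nabla u_t,\nabla u_t\rangle .
\end{align*}
By \eqref{eq:T} the curvature term is at most $4\langle T\nabla u_t,\nabla u_t\rangle$. Hence $(\partial_t-\Delta)q_t\leq2q_t$.

It follows that $2te^{-2t}q_t+|u_t|^2$ is a subsolution of the heat equation. The maximum principle gives $q_t\leq e^{2t}\|u_0\|_\infty^2/2t$. We apply this on the last $\min(t/2,1)$ units of the time interval $[0,t]$, and obtain
\[
\sqrt{q_t}\leq e\,(t^{-1/2}+1)\,e^{-J_0t/2}\|h\|_\infty .
\]
As $\sqrt q$ is a pointwise seminorm, integrating in $t$ proves the lemma.
\end{proof}

On the trivial line bundle we let $G$ be $d^*$ composed with the Green operator of $S$. It is bounded for $\|\cdot\|_\infty$, and $dGh$ is $h$ minus its mean. This defines $G$ on $\End\W_N$, whose spin $0$ summand consists of the scalars. Its norm there is bounded independently of $N$.

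\begin{lem}\label{lem:rankone}
Let $h\in\Omega^2(\End\W_N)$ be at each point a sum of two operators of rank at most one and of norm at most $M$. Then $\|Gh\|_\infty\leq CMN^{-1/6}$.
\end{lem}

\begin{proof}
Complexify a fibre, so that $\SU(2)$ acts unitarily on it. Let $(T_k)$ be an orthonormal basis of the spin $J$ summand of the endomorphisms. By Schur's lemma, $\sum_kT_kT_k^*=\frac{2J+1}{2N+1}\Id$. For unit vectors $x,y$ we get
\[
\sum_k|\langle T_kx,y\rangle|^2\leq\sum_k|T_k^*y|^2=\frac{2J+1}{2N+1}.
\]
So the part of $h$ of spin less than $J_0$ has norm at most $CMJ_0N^{-1/2}$. By Lemma \ref{lem:G}, the image under $G$ of the remaining part has norm at most $CMJ_0^{-1/2}$. Take $J_0=N^{1/3}$.
\end{proof}

\subsection{Peak forms}

Set $\tau=N^{-1/2}\log N$.

\begin{lem}\label{lem:peak}
For large $N$ and every $x\in S$ there are forms $\varphi_x\in\Omega^1(\W_N)$ and $\varphi_x'\in\Omega^1(\W_N^*)$, supported in the disc $B(x,2\tau)$, with the following properties.
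\begin{itemize}
\item[(i)] The forms $\varphi_x,\varphi_x',d\varphi_x,d\varphi'_x$ have norm at most $1$.
\item[(ii)] The scalar $2$-form $\varphi'_x\wedge\varphi_x$ is non-negative. Its integral $m_N$ is independent of $x$, and $m_N\geq1/(CN)$.
\item[(iii)] For every $v\in Y$ and every $\mu$, the components of $\varphi_x(v)$ and $\varphi_x'(v)$ along $\lb_\mu(v)$ have norm at most $CN^{-1/4}$.
\end{itemize}
\end{lem}

\begin{proof}
Use the disc model centred at $x$, with coordinate $z$, and trivialize the flat bundles. Let $\zeta_\pm\in\mathbb C^2$ be conjugate unit eigenvectors of the rotations about $x$. Label them so that $\zeta_++z\zeta_-$ is an eigenvector of the rotations about $z$. In the metric at $z$, this vector has norm $(1-|z|^2)^{1/2}$. The form
\[
\Phi=(\zeta_++z\zeta_-)^{2N}dz
\]
takes values in $\W_N\otimes\mathbb C$. It is holomorphic, hence closed. For a unit vector $v$ at distance $\varrho$ from $x$,
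\[
|\Phi(v)|=\tfrac12(1-|z|^2)^{N+1}=\tfrac12\cosh(\varrho/2)^{-2N-2}.
\]

Let $\mathsf b$ be the invariant bilinear form of $\W_N$, normalized to give an isometry $\W_N\to\W_N^*$. We have $\mathsf b(\Phi\wedge\Phi)=0$. By invariance, $\mathsf b(\Phi\wedge\bar\Phi)$ is a constant of modulus one times $\frac12(1-|z|^2)^{2N+2}\vol$. So for a suitable $\xi\in\mathbb C$ of modulus one,
\[
\mathsf b\big(\mathrm{Re}(\xi\Phi)\wedge\mathrm{Re}\,\Phi\big)=\tfrac14\cosh(\varrho/2)^{-4N-4}\,\vol .
\]

Let $0\leq\chi\leq1$ be a radial cutoff supported in $B(x,2\tau)$, equal to $1$ on $B(x,\tau)$, with $|d\chi|\leq2/\tau$. Put $\varphi_x=\chi\,\mathrm{Re}\,\Phi$ and $\varphi_x'=\chi\,\mathsf b(\mathrm{Re}(\xi\Phi),\cdot)$. On the support of $d\chi$ we have $|\Phi|\leq e^{-(\log N)^2/5}$, which gives (i). For (ii), note that the density is bounded below on $B(x,N^{-1/2})$.

Finally, $\Phi(v)$ is a multiple of $\big((e_1\pm ie_2)/\sqrt2\big)^{2N}$, where $e_1,e_2$ are unit eigenvectors of $\Psi(v)$ on $\W_{1/2}$. The squared norms of the components of this unit vector are $2^{-2N}\binom{2N}{k}\leq CN^{-1/2}$. The isometry defined by $\mathsf b$ sends eigenlines to eigenlines, so (iii) holds for both forms.
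\end{proof}

\subsection{An approximate solution}

Let $d^E$ be the exterior derivative of $\nabla^E$ on $\End E$. Let $\mathcal K\subset\Omega^2(\End E)$ be the kernel of its adjoint, which is finite-dimensional, and let $\Pi$ be the orthogonal projection onto $\mathcal K$. Elliptic theory gives a pseudodifferential operator $G_E$ of order $-1$ with $d^EG_E=\Id-\Pi$. These objects do not depend on $N$. Let $F$ be the curvature of $\nabla^E$.

\begin{prop}\label{prop:approx}
For large $N$ there are forms $a\in\Omega^1(\Hom(\W_N,E))$ and $a'_\sigma\in\Omega^1(\Hom(E,\W_N))$, the second depending continuously on $\sigma\in\mathcal K$, with the following properties for $\|\sigma\|_\infty\leq1$.
\begin{itemize}
\item[(i)] The forms $a,a'_\sigma,da,da'_\sigma$ have norm at most $C\log N$.
\item[(ii)] The components of $a(v)$ and $a'_\sigma(v)$ along each $\lb_\mu(v)$ have norm at most $CN^{-1/4}\log N$.
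\item[(iii)] The form $h_\sigma=a\wedge a'_\sigma+F-\sigma$ satisfies $\|\Pi h_\sigma\|_\infty+\|G_Eh_\sigma\|_\infty\leq N^{-1/7}$.
\item[(iv)] $\|G(a'_\sigma\wedge a)\|_\infty\leq N^{-1/7}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $r_E$ be the rank of $E$. Take the Voronoi cells $P$ of a maximal $4r_E\tau$-separated set $\{x_P\}$ in $S$. Each cell has diameter at most $C\tau$ and contains $r_E$ disjoint discs of radius $2\tau$. Let $\varphi_{P,i},\varphi'_{P,i}$ be the peak forms of these discs.

On each cell choose an orthonormal frame $(e_i)$ of $E$ with uniformly bounded derivatives. Let $F_P$ be the endomorphism that is constant in this frame and equals $F-\sigma$ at $x_P$. Put $t_P=(\area(P)/m_N)^{1/2}$, so that $t_P\leq C\log N$. Define
\[
a=\sum_{P,i}t_P\,e_i\otimes\varphi'_{P,i},\qquad a'_\sigma=-\sum_{P,i}t_P\,\varphi_{P,i}\otimes(e_i^*\circ F_P).
\]
The terms of each sum have disjoint supports. So (i) and (ii) follow from Lemma \ref{lem:peak}, and (iv) follows from Lemma \ref{lem:rankone} with $M=C(\log N)^2$.

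In the frame $(e_i)$ we have $\int_Pa\wedge a'_\sigma=-\area(P)F_P$. Hence
\[
\Big|\int_Ph_\sigma\Big|\leq C\tau\area(P),\qquad\int_P|h_\sigma|\leq C\area(P).
\]
Summing over the cells, every Lipschitz section $\psi$ of $\End E$ satisfies
\begin{equation}\label{eq:weak}
\Big|\int_S\langle h_\sigma,\psi\rangle\Big|\leq C\tau\,\big(\|\psi\|_\infty+\mathrm{Lip}\,\psi\big).
\end{equation}
In particular $\|\Pi h_\sigma\|_\infty\leq C\tau$.

Since $G_E$ has order $-1$, its kernel is $O(\mathrm{dist}^{-1})$ and the derivative of its kernel is $O(\mathrm{dist}^{-2})$. Split the kernel with a smooth cutoff at distance $\tau^{1/3}$. The near part contributes at most $C\tau^{1/3}\|h_\sigma\|_\infty\leq C\tau^{1/3}(\log N)^2$ to $G_Eh_\sigma$. By \eqref{eq:weak} the far part contributes at most $C\tau\cdot\tau^{-2/3}$. This proves (iii) for large $N$.
\end{proof}

\subsection{An exact solution}

\begin{prop}\label{prop:exact}
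For large $N$ there are $\sigma\in\mathcal K$ with $\|\sigma\|_\infty\leq1$ and a smooth flat connection on $E\oplus\W_N$, with unimodular holonomy, of the form
\[
\begin{pmatrix}\nabla^E&a\\a'_\sigma&D\end{pmatrix}+e,
\]
where the $1$-form $e$ has operator norm at most $CN^{-1/8}$.
\end{prop}

\begin{proof}
Write $\nabla^E=D+A$. We look for a connection
\[
\mathbb D=\begin{pmatrix}\nabla^E+b&w\\w'&D+b'\end{pmatrix},\qquad w=a+u,\quad w'=a'_\sigma+u' .
\]
Define
\begin{align*}
H_1&=h_\sigma+b\wedge b+(w\wedge w'-a\wedge a'_\sigma),&H_2&=da+(A+b)\wedge w+w\wedge b',\\
H_3&=da'_\sigma+w'\wedge(A+b)+b'\wedge w',&H_4&=b'\wedge b'+w'\wedge w .
\end{align*}
The curvature of $\mathbb D$ is
\[
\begin{pmatrix}\sigma+d^Eb+H_1&du+H_2\\du'+H_3&db'+H_4\end{pmatrix}.
\]
Consider the map
\[
(\sigma,b,u,u',b')\longmapsto-(\Pi H_1,\ G_EH_1,\ GH_2,\ GH_3,\ GH_4),
\]
on the closed convex set of continuous data with
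\[
\|\sigma\|_\infty,\|b\|_\infty,\|b'\|_\infty\leq N^{-1/8},\qquad\|u\|_\infty,\|u'\|_\infty\leq N^{-1/3}.
\]

We check that this set is preserved when $N$ is large. The forms $H_2,H_3$ have norm at most $C\log N$. All summands of $\Hom(\W_N,E)$ and $\Hom(E,\W_N)$ have spin at least $N/2$. So Lemma \ref{lem:G} bounds $GH_2$ and $GH_3$ by $CN^{-1/2}\log N$.

Next, $H_1-h_\sigma$ and $H_4-a'_\sigma\wedge a$ have norm at most $C(N^{-1/4}+N^{-1/3}\log N)$. The operators $\Pi,G_E,G$ are bounded independently of $N$. By Proposition \ref{prop:approx}(iii) and (iv), the three remaining components have norm at most $CN^{-1/7}$. This proves the claim.

The map is continuous. It is compact, because $G$ and $G_E$ have order $-1$ and $\mathcal K$ is finite-dimensional. Schauder's theorem gives a fixed point, which is smooth by elliptic regularity.

At the fixed point, the first diagonal block of the curvature is
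\[
-\Pi H_1-(\Id-\Pi)H_1+H_1=0 .
\]
The off-diagonal blocks vanish too. The last block is a constant multiple of $\Id\cdot\vol$, namely the mean of the scalar part of $H_4$. But the trace of the curvature is the exact form $d\tr(\mathbb D-D)$, so this constant is zero. Hence $\mathbb D$ is flat.

Let $\mathsf n$ be the rank of $E\oplus\W_N$. The form $\vartheta=\tr(\mathbb D-D)/\mathsf n$ is closed, and $\|\vartheta\|_\infty\leq CN^{-1/2}$. The connection $\mathbb D-\vartheta\,\Id$ is flat, preserves the $D$-parallel volume form, and has the required shape.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Take the connection of Proposition \ref{prop:exact}. Apply on $E$ the given conjugacy with $\bigoplus_i\D_i$. It does not depend on $N$, so it changes all estimates by constant factors only.

Let $\D_0$ be the direct sum displayed in the theorem. The cocycle becomes $\D_0-Q-Q'$, where $\|Q'\|\leq CN^{-1/8}$ and $Q$ comes from $a$ and $a'_\sigma$. Thus $\|Q\|\leq C\log N$, and $Q$ only has blocks between some $\D_i$ and some $\lb_\mu$. By Proposition \ref{prop:approx}(ii), each block has norm at most $CN^{-1/4}\log N$.

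The distance from $\mu\in\nu+\Z$ to the rates of $\D_i$ is at least $(1+|\mu|)/C$. Lemma \ref{lem:remove}(i), applied block by block, gives $Z$ with $\D_0Z-Z\D_0=Q$ and
\[
\|Z\|\leq CN^{-1/4}\log N\,\Big(\sum_\mu(1+|\mu|)^{-2}\Big)^{1/2}\leq CN^{-1/4}\log N .
\]
By Lemma \ref{lem:remove}(ii), the cocycle is conjugate to a perturbation of $\D_0$ of size $O(N^{-1/4}(\log N)^2+N^{-1/8})$.
\end{proof}

\section{Anosov representations}\label{sec:main}

\subsection{Proof of the main theorems}

\begin{lem}\label{lem:stable}
For every real vector bundle $\E\to Y$ and every large $n$, there is a sum of line bundles $\E'$ such that $\E\oplus\E'\simeq\lb\otimes\R^n$.
\end{lem}

\begin{proof}
By the Leray--Hirsch theorem, $H^*(Y,\Z/2)$ is a free $H^*(S,\Z/2)$-module with basis $1,w_1(\lb)$. So $H^2(Y,\Z/2)$ is spanned by products $xy$ of classes of degree one.

Write $L_x$ for the line bundle with $w_1=x$. The sum $L_x^{\oplus3}\oplus L_y^{\oplus3}\oplus L_{x+y}$ has $w_1=0$ and $w_2=xy$. Hence we can add line bundles to $\E\otimes\lb$ to make first $w_1$ and then $w_2$ vanish, and add trivial lines to reach any large rank. A bundle of rank at least $4$ over a $3$-manifold with $w_1=w_2=0$ is trivial. Tensor again with $\lb$.
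\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
After adding a constant, the rates of $\D$ lie in a compact subinterval of $(0,1)$. Take $\E'$ and $n$ from Lemma \ref{lem:stable}. Give the $n-r$ lines of $\E'$ cocycles with distinct constant rates in $(1,2)$. The isomorphism $\E\oplus\E'\simeq\lb\otimes\R^n$ can be chosen smooth and isometric. It carries the sum of these cocycles to $\nabla_X-B_0$, for a continuous map $B_0:Y\to M_n(\R)$.

Let $\nu=0$ if $d$ is odd and $\nu=\frac12$ if $d$ is even. We apply Proposition \ref{prop:conn} with the following data:
\begin{itemize}
\item $B=B_0+\nu-\frac14$;
\item $\eta$ is diagonal, with distinct entries in $(0,\frac18)$;
\item $2s\equiv1\pmod4$, and $\Lambda\in\frac12+2\Z$ with $\Lambda\geq3$.
\end{itemize}
Then $c=\Lambda s+\nu-\frac14$ belongs to $\nu+\Z$, and $\Lambda\mu\in\frac14+\frac12\Z$ for every $\mu$. The cocycle \eqref{eq:model} is the orthogonal sum of the following pieces.
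\begin{itemize}
\item The block $\mu=s$ is the sum of $\D-c$, with rates in $(c,c+1)$, and of $n-r$ lines with rates in $(c+1,c+2)$.
\item The block $\mu=-s$ is the image of the previous one under the flip, with time reversed. It has the opposite rates.
\item The other blocks are sums of lines with distinct constant rates. These rates lie in $(-c,c)$, at distance at least $\frac18$ from $\frac12\Z$.
\end{itemize}
The rate intervals of these pieces are separated from each other, and from $\nu+\Z$, by some $\omega>0$ that does not depend on $s$ and $\Lambda$.

Take $\delta=\min(\omega/10,\epsilon/4)$, and then $s$ and $\Lambda$ large. By Proposition \ref{prop:conn} and Lemma \ref{lem:cones}, we obtain a connection on $E=\W_s\otimes\R^n$ whose cocycle is conjugate to a direct sum of $2\delta$-perturbations of the pieces above. Their rates are still separated from each other and from $\nu+\Z$, by at least $\omega/2$.

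The rank of $E$ is even. So every large $d$ of the chosen parity equals $\operatorname{rank}E+2N+1$ for a large $N\in\nu+\Z$. Theorem \ref{thm:flat} gives a flat connection on $E\oplus\W_N$, and we let $\rho$ be its holonomy.

Apply Lemma \ref{lem:cones} once more, with gap $\omega/2$. For large $N$, the bundle $V_\rho$ has a dominated splitting with one summand for each piece of $E$ and one for each eigenline of $\W_N$. The summand corresponding to $\E$ is conjugate to a perturbation of $\D-c$ of size $2\delta+O(N^{-1/8})\leq\epsilon$. It is preceded by exactly $p=(N-c)+(n-r)$ lines. The rates of the unperturbed pieces are symmetric about $0$, which gives (ii).

For finitely many cocycles of rank $r$, the parameters $n,s,\Lambda$ can be chosen in common. Then $p$ depends only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Give $L_i$ the cocycle with rate $a_i=f_{i+1}+\dots+f_k$, so that $a_k=0$. The sum $\D$ of these cocycles has rates in an interval of length less than $1$. Apply Theorem \ref{thm:A} with error $\epsilon'=\min(\epsilon/4,\min_i\min_Yf_i/10)$.

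By Lemma \ref{lem:cones}, the summand given by Theorem \ref{thm:A}(i) has a dominated splitting into lines isomorphic to $L_0,\dots,L_k$. Their rates are within $2\epsilon'$ of $c+a_i$. By the symmetry $j\mapsto d-j$, the bundle $V_\rho$ now has a dominated splitting of every index. So $\rho$ is Borel Anosov.

Integrating the rates along a closed geodesic gives
\[
\Big|\lambda_{p+1+i}(\gamma)-\int_\gamma(c+a_i)\Big|\leq2\epsilon'\ell(\gamma).
\]
Since $a_{i-1}-a_i=f_i$, the estimate follows by taking differences.
\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that $\rho$ is Anosov for $\alpha_j$ and that $\alpha_j(\gamma)\geq t\,\ell(\gamma)$ for all $\gamma$. The entropy of $\alpha_j$ is then at most $1/t$. This entropy is at least the Hausdorff dimension of the limit set in the Grassmannian, by \cite{GMT,PSW} applied to $\Lambda^j\rho$. The limit set is a topological circle, so $t\leq1$.

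Hence Theorem \ref{thm:B} fails for $k=1$ and any constant $f_1>1$. For the same reason, Theorem \ref{thm:A} fails for the sum of two lines with constant rates differing by more than $1$.
\end{rem}

\subsection{Connected components}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The summands of a dominated splitting vary continuously with $\rho$. Their isomorphism classes are therefore constant on each connected component.

(i) The group $H^1(Y,\Z/2)$ has order $2^{2g+1}$. Fix $k$, and apply Theorem \ref{thm:B} with $f_i=1/(k+1)$ to all the choices of $L_0,\dots,L_k$. By the last statement of Theorem \ref{thm:A}, the index $p$ can be taken to be the same for all of them. So there are at least $2^{(2g+1)(k+1)}$ components for all large $d$.

(ii) The group $H^2(Y,\Z)$ has rank $2g$. Let $\E$ be an oriented plane bundle whose Euler class $e$ has infinite order, and let $\D=\nabla_X$. Theorem \ref{thm:A} gives a representation $\rho$ with $V_{p+1}\simeq\E$. It is Anosov for all simple roots other than $\alpha_j,\alpha_{d-j}$, where $j=p+1$.

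A mapping class induces an orbit equivalence of the geodesic flow. Precomposing $\rho$ with it pulls the splitting back by this homeomorphism of $Y$. The induced action on $H^2(Y,\mathbb Q)\simeq H_1(S,\mathbb Q)$ is the standard one, and its non-zero orbits are infinite. So the invariant $\pm e$ takes infinitely many values on the mapping class group orbit of $\rho$.
\end{proof}

\end{document}
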